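\documentclass{amsart}
\usepackage{amsmath,amssymb,amsthm,fullpage}

\newtheorem{claim}{Claim}[section]
\newtheorem{conj}[claim]{Conjecture}
\newtheorem{thm}{Theorem}
\newtheorem{prop}[claim]{Proposition}
\newtheorem{cor}[claim]{Corollary}
\newtheorem{lem}[claim]{Lemma}
\theoremstyle{definition}
\newtheorem{defi}[claim]{Definition}
\newtheorem{rem}[claim]{Remark}
\newtheorem{ex}[claim]{Example}
\numberwithin{equation}{section}

\newcommand{\F}{\mathbb F}
\newcommand{\Z}{\mathbb Z}
\newcommand{\step}[1]{\medskip\noindent\framebox{#1.}}

\title{Zeros of polynomials modulo a prime in small boxes and in sets of small doubling}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Let $f\in\F_p[x_1,\ldots,x_n]$ have degree $d\ge2$ and an absolutely irreducible leading form. By analogy with dimension growth over the integers, one expects $f$ to have $O(M^{n-2+\epsilon}+M^{n+\epsilon}/p)$ zeros in any cube of side $M$. Complete exponential sums give nothing beyond the trivial bound $dM^{n-1}$ when $M\le\sqrt p$, and the recent planar incidence theorems over $\F_p$ lead to the exponent $n-4/3$.

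We show that the number of zeros is
$$\ll_{d,n}\left(M^{n-2+\frac3{r+1}}+\frac{M^n}p\right)(\log M)^r$$
for all $2\le M\le p$, where $r$ is the Birch rank of the leading form. The expected bound therefore holds as soon as $r\ge3/\epsilon$, whatever the degree. We prove the same estimate with the cube replaced by $A^n$, where $A$ is any set of bounded doubling in any field.
\end{abstract}

\maketitle

\section{Introduction}

Let $f\in\F_p[x_1,\ldots,x_n]$ be a polynomial of degree $d\ge2$ with leading form $f_d$. Let $B\subset\F_p^n$ be a cube of side $M\le p$, that is, a product of $n$ intervals of $M$ consecutive residues. A classical problem is to estimate
$$N(f,B)=\#\{x\in B:\ f(x)=0\}.$$
The Schwartz--Zippel lemma gives the trivial bound
\begin{equation}\label{eq: trivial}N(f,B)\le dM^{n-1},\end{equation}
which holds for any product of $n$ sets of size $M$ in any field.

Over the integers one can save a further factor of $M$. If $f_d$ is absolutely irreducible, then $f$ has $O_{d,n,\epsilon}(M^{n-2+\epsilon})$ integer zeros in a cube of side $M$. This \emph{dimension growth} bound is due to Browning, Heath-Brown and Salberger \cite{BHS06} for $d\ge6$; see \cite{BPW26} for lower degrees and later work. Modulo $p$ the average number of zeros has to be added, so the natural analogue is the following

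\begin{conj}\label{conj: main}
If $f_d$ is absolutely irreducible, then for every $\epsilon>0$ and every cube $B$ of side $M\le p$,
\begin{equation}\label{eq: conj}N(f,B)\ll_{d,n,\epsilon}M^{n-2+\epsilon}+\frac{M^{n+\epsilon}}p.\end{equation}
\end{conj}

Neither term can be lowered in a bound valid for all $d\ge2$. Averaging over the constant term of $f$ produces at least $M^n/p$ zeros. Also $x_1^2+\ldots+x_n^2$ takes at most $nM^2$ values on $[1,M]^n$, so it takes one of them at least $M^{n-2}/n$ times.

\medskip
\noindent{\bf Convention.} Implied constants may depend on $d$ and $n$, unless a subscript lists their dependence explicitly. They never depend on the field, the coefficients of $f$ or the sets in which zeros are counted. For a field of characteristic zero we put $p=\infty$ and $1/p=0$.
\medskip

Large cubes are well understood. Fujiwara \cite{Fuj88}, Fouvry \cite{Fou00}, and Fouvry and Katz \cite{FK01} obtained asymptotic formulas for $N(f,B)$ under various geometric hypotheses when $M$ is somewhat larger than $\sqrt p$. Their error terms contain $p^{(n-1)/2}$, which is no better than (\ref{eq: trivial}) for $M\le\sqrt p$. The problem of smaller cubes is discussed by Mak and Zaharescu \cite{MZ13} and by Shparlinski \cite{Shp13}, who went below $\sqrt p$ for some systems with multiplicative structure.

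For general $f$ the classical methods for small cubes deteriorate with the degree. The savings from Weyl differencing \cite{Bir62,Sch84} and from Vinogradov's mean value theorem \cite{CCG14,Ker12} tend to zero as $d$ grows with $n$ fixed. Lifting the congruence to an equation over $\Z$, as is done for curves in \cite{CCG14,MS18}, requires $M\le p^c$ with $c$ tending to zero.

Recently Lewko \cite{Lew26} and, independently, Miao and Xie \cite{MX26} proved the Szemer\'edi--Trotter theorem over $\F_p$, and Le Quang-Ham \cite{Le26} extended it to two-parameter families of curves. Applied to the translates of an absolutely irreducible plane curve other than a line, this gives $O(M^{2/3}+M^2/p)$ points in a square of side $M$. Cutting a hypersurface into such curves leads to
\begin{equation}\label{eq: slices}N(f,B)\ll M^{n-\frac43}+\frac{M^n}p.\end{equation}
We know of no better general bound for $M\le\sqrt p$ with an exponent independent of $d$.

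Our results are stated in terms of the rank introduced by Birch \cite{Bir62}.

\begin{defi}
Let $k$ be a field and let $f\in k[x_1,\ldots,x_n]$ have degree $d\ge2$. The \emph{rank} of $f$ is
$$r=n-\dim\{x\in\overline k^n:\ \nabla f_d(x)=0\}.$$
\end{defi}

If $p\nmid d$, then $r=n$ means that $f_d$ is nonsingular. If $r\ge3$, then $f_d$ is absolutely irreducible. Our first main result is the following

\begin{thm}\label{thm: cubes}
Let $f\in\F_p[x_1,\ldots,x_n]$ have degree $d\ge2$ and rank $r$. Then for every cube $B$ of side $2\le M\le p$,
$$N(f,B)\ll\left(M^{n-2+\frac3{r+1}}+\frac{M^n}p\right)(\log M)^r.$$
\end{thm}

The exponent is smaller than the one in (\ref{eq: slices}) for every $r\ge4$, and it tends to the optimal value $n-2$ as $r$ grows.

\begin{cor}\label{cor: eps}
Let $\epsilon>0$. The bound (\ref{eq: conj}) holds for every polynomial of degree $d\ge2$ and rank at least $3/\epsilon$.
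\end{cor}

\begin{proof}
We have $3/(r+1)<\epsilon$, so the logarithms in Theorem \ref{thm: cubes} can be absorbed.
\end{proof}

\begin{ex}
Consider the Dwork polynomial $f=x_1^n+\ldots+x_n^n-ax_1\cdots x_n$, where $p\nmid n$ and $a^n\ne n^n$. If $\nabla f(x)=0$, then $nx_i^n=ax_1\cdots x_n$ for all $i$. Multiplying these equations shows that $x_1\cdots x_n=0$, and then $x=0$. Hence $r=n$, and Theorem \ref{thm: cubes} applies with the exponent $n-2+3/(n+1)$.
\end{ex}

The only property of an interval that we use is that its sumsets are small. For a finite set $A\subset k$ we write $N(f,A^n)$ for the number of zeros of $f$ in $A^n$. Our second main result treats polynomials of full rank and is explicit in the degree.

\begin{thm}\label{thm: full}
Let $k$ be a field of characteristic $p$, let $n\ge2$, and let $f\in k[x_1,\ldots,x_n]$ have degree $d\ge2$ and rank $n$. Let $A\subset k$ satisfy $|A|=M\ge2$ and $|A+A|\le KM$. Then
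$$N(f,A^n)\ll_nd^{n+2}K^{n(n+1)}\left(M^{n-2+\frac3{n+1}}+\frac{M^n}p\right)(\log M)^n.$$
\end{thm}

For $n\ge3$, bounded $K$ and $M\le\sqrt p$, this improves on (\ref{eq: trivial}) even when $d$ is a small power of $M$. Our last main result allows any rank.

\begin{thm}\label{thm: general}
Let $k,A,M,K$ be as in Theorem \ref{thm: full}, and let $f\in k[x_1,\ldots,x_n]$ have degree $d\ge2$ and rank $r$. Then for some $C=C(d,n)$,
$$N(f,A^n)\ll K^C\left(M^{n-2+\frac3{r+1}}+\frac{M^n}p\right)(\log M)^r.$$
\end{thm}

It follows that polynomials of large rank expand sets of small doubling almost quadratically.

\begin{cor}
In the setting of Theorem \ref{thm: general},
$$|f(A^n)|\gg K^{-C}(\log M)^{-r}\min\left(M^{2-\frac3{r+1}},\,p\right).$$
\end{cor}

\begin{proof}
All the polynomials $f-\lambda$ have rank $r$. Apply Theorem \ref{thm: general} to each term of $M^n=\sum_{\lambda\in f(A^n)}N(f-\lambda,A^n)$.
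\end{proof}

\begin{rem}
We do not prove Conjecture \ref{conj: main} in full: for a fixed rank our exponent exceeds the conjectured one by $3/(r+1)$. What Corollary \ref{cor: eps} settles is the case of large rank, with a threshold that does not depend on the degree.
\end{rem}

\begin{rem}
For sums of polynomials in one variable each, the planar incidence bound can be iterated, as was done over the reals in \cite{IKRT06}, and this also gives exponents approaching $n-2$. That argument depends on separating the variables, which is not possible for general $f$.
\end{rem}

In Section 2 we derive Theorem \ref{thm: full} from two propositions, which are proved in Sections 3 and 4. Section 5 deduces Theorems \ref{thm: cubes} and \ref{thm: general}.

\section{General strategy and proof of Theorem \ref{thm: full}}

Let $X$ be the hypersurface $f=0$. If $X$ has many points in $A^n$, then many of the hypersurfaces $b-X$, with $b$ in a sumset of $A^n$, pass through each point of $A^n$. We construct a polynomial, depending on an auxiliary point $t\in X$, that vanishes on all of them. The large number of incidences then forces it to vanish to high order in tangent directions. This mechanism is due to Lewko \cite{Lew26} for lines, and Le Quang-Ham \cite{Le26} carried it out for curves using iterated tangent derivatives.

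In higher dimensions there are two difficulties. The zeros of $f$ in $A^n$ may lie on further hypersurfaces of low degree, so a polynomial of low degree in $t$ can vanish at all of them without vanishing on $X$. Also, the planar B\'ezout count of tangencies is not available. We deal with both by keeping only the terms of top degree in $t$. This replaces $X$ by a tangent hyperplane, whose coefficients are the partial derivatives of $f_d$. A count of standard monomials in these derivatives handles the first difficulty. Since the contact is now along constant directions, a zero estimate of the kind used in transcendence theory handles the second.

We write $lA$ for the set of sums of $l$ elements of $A$, with $0A=\{0\}$. For a vector $v$ we write $\partial_v=\sum_jv_j\,\partial/\partial x_j$. Given vectors $v_1,\ldots,v_n$, we put $\partial^\alpha=\partial_{v_1}^{\alpha_1}\cdots\partial_{v_n}^{\alpha_n}$ and $|\alpha|=\sum_i\alpha_i$.

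\begin{defi}
Let $L\supset k$ be a field. A basis $v_1,\ldots,v_n$ of $L^n$ is \emph{$k$-generic} if every $k$-subspace $H\subset k^n$, together with any $n-\dim H$ of the vectors $v_i$, spans $L^n$ over $L$.
\end{defi}

\begin{prop}\label{prop: aux}
Let $f$ be as in Theorem \ref{thm: full}, and let $A\subset k$ satisfy $0\in A$, $|A|=M\ge2$ and $N(f,A^n)\ge1$. Put $V=|(n+1)A|^n$. Then there exist an algebraically closed field $L\supset k$, a $k$-generic basis $v_1,\ldots,v_n$ of $L^n$, integers $D\ge1$ and $1\le T_1,\ldots,T_n\le M$, and a nonzero $G\in L[x_1,\ldots,x_n]$ such that
\begin{equation}\label{eq: sizes}N(f,A^n)\ll_nd^nD(\log M)^n,\qquad T_1\cdots T_n\gg_n\frac DM,\qquad\deg G\ll_n\frac{d^2V}D\end{equation}
and
\begin{equation}\label{eq: vanishing}\partial^\alpha G(a)=0\quad\text{for all }a\in(nA)^n\text{ and all }\alpha\text{ with }0\le\alpha_i\le n(T_i-1).\end{equation}
\end{prop}

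\begin{prop}\label{prop: zero}
Let $A\subset k$ satisfy $0\in A$ and $|A|=M\le p$. Let $L\supset k$ be algebraically closed, let $v_1,\ldots,v_n$ be a $k$-generic basis of $L^n$, and let $1\le T_1,\ldots,T_n\le M$ be integers. If a nonzero $G\in L[x_1,\ldots,x_n]$ satisfies (\ref{eq: vanishing}), then
$$\deg G\ge\min\left(p,\ M(T_1\cdots T_n)^{1/n}\right).$$
\end{prop}

We will also use the Pl\"unnecke--Ruzsa inequality \cite[\S6.5]{TV06}: if $|A+A|\le K|A|$, then
\begin{equation}\label{eq: PR}|lA-mA|\le K^{l+m}|A|\qquad(l,m\ge0).\end{equation}

\begin{proof}[Proof of Theorem \ref{thm: full}]
If $M>p$ the assertion follows from (\ref{eq: trivial}), so let $M\le p$. Translating the variables does not change $f_d$, so we may assume $0\in A$. We may also assume $N(f,A^n)\ge1$.

Apply Proposition \ref{prop: zero} to the polynomial given by Proposition \ref{prop: aux}. By (\ref{eq: sizes}) we obtain
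$$p\ll_n\frac{d^2V}D\qquad\text{or}\qquad M^{n-1}D\ll_n\left(\frac{d^2V}D\right)^n.$$
By (\ref{eq: PR}) we have $V\le K^{n(n+1)}M^n$. Hence in both cases
$$D\ll_nd^2K^{n(n+1)}\left(\frac{M^n}p+M^{\frac{n^2-n+1}{n+1}}\right).$$
Since $n^2-n+1=(n+1)(n-2)+3$, the first bound in (\ref{eq: sizes}) completes the proof.
\end{proof}

\section{Proof of Proposition \ref{prop: aux}}

We begin by finding many monomials in the partial derivatives of $f_d$ that are independent on the zeros of $f$, even modulo terms of lower degree. A set $S\subset\Z_{\ge0}^n$ is a \emph{down-set} if $\alpha\in S$ and $0\le\beta_i\le\alpha_i$ for all $i$ imply $\beta\in S$.

\begin{lem}\label{lem: box}
A nonempty down-set $S\subset\{0,\ldots,Q-1\}^n$ contains a box $\prod_i\{0,\ldots,\delta_i-1\}$ with
$$|S|\le\delta_1\cdots\delta_n(1+\log Q)^n.$$
\end{lem}

\begin{proof}
Choose $\alpha\in S$ maximizing $\prod_i(\alpha_i+1)$ and put $\delta_i=\alpha_i+1$. The box lies in $S$, and
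$$|S|\le\sum_{\beta\in S}\frac{\delta_1\cdots\delta_n}{\prod_i(\beta_i+1)}\le\delta_1\cdots\delta_n\Big(\sum_{j=1}^Q\frac1j\Big)^n.\qedhere$$
\end{proof}

\begin{lem}\label{lem: standard}
Let $k'\supset k$ be a field. Let $g_1,\ldots,g_n\in k'[t]=k'[t_1,\ldots,t_n]$ be forms of degree $d-1\ge1$ whose only common zero over $\overline{k'}$ is the origin. Let $P\subset A^n$ be nonempty, where $|A|=M$, and let $J\subset k'[t]$ be the ideal spanned by the leading forms of the polynomials vanishing on $P$. Then there are integers $1\le\delta_1,\ldots,\delta_n\le nM$ such that
\begin{enumerate}
\item[(i)] the products $g^\beta=g_1^{\beta_1}\cdots g_n^{\beta_n}$ with $0\le\beta_i<\delta_i$ are linearly independent modulo $J$;
\item[(ii)] $\delta_1\cdots\delta_n\le|P|\le d^n\delta_1\cdots\delta_n(1+\log(nM))^n$.
\end{enumerate}
\end{lem}

\begin{proof}
The ring $k'[t]/J$ is the graded ring associated with the degree filtration on the ring of functions $P\to k'$, so it has dimension $|P|$. The polynomial $\prod_{a\in A}(t_i-a)$ vanishes on $P$, so $t_i^M\in J$ for each $i$. Hence $J$ contains every form of degree at least $nM$.

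The forms $g_i$ are a regular sequence, so $k'[t]/(g_1,\ldots,g_n)$ has dimension $(d-1)^n$. By the graded Nakayama lemma, $k'[t]$ is generated by $(d-1)^n$ elements as a module over $k'[g_1,\ldots,g_n]$. Therefore the image $R$ of the homomorphism
$$k'[u_1,\ldots,u_n]\to k'[t]/J,\qquad u_i\mapsto g_i,$$
satisfies $|P|/d^n\le\dim R\le|P|$.

Fix a monomial order on $k'[u_1,\ldots,u_n]$. Let $S$ be the set of $\beta$ for which $u^\beta$ is not the leading monomial of any element of the kernel. Then $S$ is a down-set, and the $g^\beta$ with $\beta\in S$ form a basis of $R$. Every $u^\beta$ with $|\beta|\ge nM$ lies in the kernel, so $S\subset\{0,\ldots,nM-1\}^n$. Now apply Lemma \ref{lem: box}.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop: aux}]
Let $k'$ be obtained from $k$ by adjoining $n^2$ indeterminates $e_{ij}$, and put $e_i=(e_{i1},\ldots,e_{in})$. We use two sets of $n$ variables, $x$ and $t$, and indicate by a superscript the set in which a derivative is taken. Put
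$$h_i(t)=\partial^t_{e_i}f(t),\qquad g_i(t)=\partial^t_{e_i}f_d(t).$$
The vectors $e_i$ form a basis and $f$ has rank $n$, so the only common zero of the $g_i$ over $\overline{k'}$ is the origin.

Apply Lemma \ref{lem: standard} to $P=\{t\in A^n:f(t)=0\}$, and renumber the $e_i$ so that $\delta_n$ is the largest of the $\delta_i$. Set
$$D=\delta_1\cdots\delta_n,\qquad T_i=\left\lceil\frac{\delta_i}{2n^2}\right\rceil\quad(i<n),\qquad T_n=1.$$
Since $\delta_i\le nM$, we have $1\le T_i\le M$ and $T_1\cdots T_n\gg_nD/M$. Lemma \ref{lem: standard}(ii) gives the first bound in (\ref{eq: sizes}). Together with (\ref{eq: trivial}) it also gives $D\le dM^{n-1}$.

\step{Interpolation} Put $E=\lceil C_0d^2V/D\rceil$, where $C_0=C_0(n)\ge1$ will be chosen shortly. Since $V\ge M^n$, we have $E\ge dM$ and $E\le2C_0d^2V/D$. Consider polynomials
$$\Phi(x,t)=\sum_{\beta:\ 0\le\beta_i<\delta_i/2}\Phi_\beta(x)g(t)^\beta,\qquad\Phi_\beta\in k'[x],\quad\deg\Phi_\beta\le E.$$
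The $\Phi_\beta$ have at least $DE^n/(2^nn!)$ coefficients in total. We require that
\begin{equation}\label{eq: interpolation}f(t)\mid\Phi(b-t,t)\quad\text{for every }b\in((n+1)A)^n.\end{equation}

The polynomial $\Phi(b-t,t)$ has degree at most $E+dn^2M\le E'$, where $E'=(n^2+1)E$. The polynomials of degree at most $E'$, taken modulo multiples of $f$, form a space of dimension
$$\binom{E'+n}n-\binom{E'-d+n}n\le d(E'+1)^{n-1}.$$
So (\ref{eq: interpolation}) amounts to at most $(n^2+2)^{n-1}dVE^{n-1}$ homogeneous linear equations in the coefficients. If $C_0>2^nn!(n^2+2)^{n-1}$, there are more unknowns than equations. Fix a solution in which not all $\Phi_\beta$ are zero.

Let $m$ be the largest value of $|\beta|$ with $\Phi_\beta\ne0$. Take new indeterminates $u_1,\ldots,u_n$, let $L$ be the algebraic closure of $k'(u_1,\ldots,u_n)$, and define
$$G(x,u)=\sum_{|\beta|=m}\Phi_\beta(x)u^\beta,\qquad v_i=u_ne_i-u_ie_n\quad(i<n),\qquad v_n=e_n.$$
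As an element of $L[x]$, the polynomial $G$ is nonzero and has degree at most $E$. This gives the last bound in (\ref{eq: sizes}).

The $v_i$ form a $k$-generic basis. Indeed, the determinant formed by a basis of $H\subset k^n$ and $n-\dim H$ of the $v_i$ is a polynomial in the $e_{ij}$ and $u_i$ over $k$. It is nonzero, because at $u=(0,\ldots,0,1)$ we have $v_i=e_i$, and the $e_i$ can be specialized to complete the basis of $H$. It remains to prove (\ref{eq: vanishing}).

\step{Tangent derivatives} For $i<n$ define a derivation of $k'[x,t]$ by
$$Y_i=h_n(t)\left(\partial^x_{e_i}-\partial^t_{e_i}\right)-h_i(t)\left(\partial^x_{e_n}-\partial^t_{e_n}\right).$$
It annihilates each $x_j+t_j$, and $Y_if(t)=-h_nh_i+h_ih_n=0$. So for every $b\in k^n$ it preserves the ideal
$$\mathfrak a_b=\big(x_1+t_1-b_1,\ \ldots,\ x_n+t_n-b_n,\ f(t)\big).$$
Condition (\ref{eq: interpolation}) says that $\Phi\in\mathfrak a_b$ for all $b\in((n+1)A)^n$.

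Fix $a$ and $\alpha$ as in (\ref{eq: vanishing}). By the choice of the $T_i$ we have $\alpha_n=0$ and $\alpha_i<\delta_i/(2n)$ for $i<n$. Put $Y^\alpha=Y_1^{\alpha_1}\cdots Y_{n-1}^{\alpha_{n-1}}$. If $\tau\in P$, then $b=a+\tau$ lies in $((n+1)A)^n$, so $Y^\alpha\Phi\in\mathfrak a_b$. Moreover $(a,\tau)$ is a zero of $\mathfrak a_b$. Consequently
\begin{equation}\label{eq: on P}\text{the polynomial }(Y^\alpha\Phi)(a,t)\in k'[t]\text{ vanishes on }P.\end{equation}

\step{Terms of top degree} Grade $k'[x,t]$ by the degree in $t$. Then $\Phi$ has degree at most $(d-1)m$, and its component of that degree is $G(x,g(t))$. The operator
$$g_n(t)\partial^x_{e_i}-g_i(t)\partial^x_{e_n}$$
is homogeneous of degree $d-1$, and it is obtained from $\partial^x_{v_i}$ by putting $u=g(t)$. It differs from $Y_i$ by an operator that raises degrees by at most $d-2$, since $\deg(h_i-g_i)\le d-2$ and differentiation in $t$ lowers degrees. By induction on $|\alpha|$, the polynomial $Y^\alpha\Phi$ has degree at most $(d-1)(m+|\alpha|)$, and its component of that degree is $(\partial^\alpha G)(x,g(t))$.

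Now put $x=a$. The form $(\partial^\alpha G)(a,g(t))$ is either zero or the leading form of the polynomial in (\ref{eq: on P}). In both cases
\begin{equation}\label{eq: in J}(\partial^\alpha G)(a,g(t))\in J.\end{equation}
For $i<n$, the degree in $u_i$ of $(\partial^\alpha G)(a,u)\in k'[u]$ is less than $\delta_i/2+\alpha_i<\delta_i$. Its degree in $u_n$ is less than $\delta_n/2+|\alpha|<\delta_n$, because $\delta_n$ is the largest of the $\delta_i$. By (\ref{eq: in J}) and Lemma \ref{lem: standard}(i), all its coefficients vanish. This is (\ref{eq: vanishing}).
\end{proof}

\section{Proof of Proposition \ref{prop: zero}}

We follow the method of Masser and W\"ustholz \cite{MW81} and Philippon \cite{Phi86} for zero estimates on algebraic groups. We give the argument in full, since we need it in positive characteristic and with a different multiplicity in each direction. The first lemma is a standard form of B\'ezout's theorem.

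\begin{lem}\label{lem: bezout}
Let $I\subset L[x_1,\ldots,x_n]$ be generated by polynomials of degree at most $E$, and suppose that its zero set is nonempty and has codimension $c\ge1$. Then
$$\sum_W\operatorname{length}(\mathcal O_W/I\mathcal O_W)\le E^c,$$
where $W$ runs over the components of codimension $c$ of the zero set and $\mathcal O_W$ is the localization of $L[x_1,\ldots,x_n]$ at the ideal of $W$.
\end{lem}

\begin{proof}
No variety of codimension less than $c$ lies in the zero set of $I$. As $L$ is infinite, we can therefore choose linear combinations $R_1,\ldots,R_c$ of the generators so that $R_j$ vanishes on no component of $\{R_1=\ldots=R_{j-1}=0\}$. Each $W$ is then a proper component of the intersection of the hypersurfaces $R_j=0$. Since $\mathcal O_W$ is Cohen--Macaulay, the intersection multiplicity along $W$ is the length of $\mathcal O_W/(R_1,\ldots,R_c)$, which is at least the length of $\mathcal O_W/I\mathcal O_W$. By B\'ezout's theorem \cite[\S12.3]{Ful98}, these multiplicities add up to at most $E^c$.
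\end{proof}

\begin{lem}\label{lem: length}
Let $W\subset L^n$ be an irreducible variety with ideal $\mathfrak p$, and let $\Lambda\subset\{1,\ldots,n\}$. Suppose that there are $Q_i\in\mathfrak p$ $(i\in\Lambda)$ with $\det(\partial_{v_j}Q_i)_{i,j\in\Lambda}\notin\mathfrak p$. Let $1\le T_i\le p$ be integers, and let $I$ be an ideal such that $\partial^\alpha Q\in\mathfrak p$ whenever $Q\in I$ and $\alpha_i<T_i$ for all $i$. Then
$$\operatorname{length}(\mathcal O_W/I\mathcal O_W)\ge\prod_{i\in\Lambda}T_i.$$
\end{lem}

\begin{proof}
Let $\mathfrak m$ be the maximal ideal of $\mathcal O_W$. The matrix $(\partial_{v_j}Q_i)$ is invertible over $\mathcal O_W$. Multiplying the $Q_i$ by its inverse, we get elements $y_i\in\mathfrak m$ $(i\in\Lambda)$ such that, modulo $\mathfrak m$, we have $\partial_{v_i}y_i\equiv1$ and $\partial_{v_j}y_i\equiv0$ for $j\in\Lambda\setminus\{i\}$. Let $\alpha,\beta$ be supported on $\Lambda$, with $|\beta|\le|\alpha|$. By the Leibniz rule, $\partial^\beta y^\alpha$ is congruent modulo $\mathfrak m$ to $\prod_i\alpha_i!$ if $\beta=\alpha$, and to $0$ otherwise.

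List the $\alpha$ that are supported on $\Lambda$ and satisfy $\alpha_i<T_i$ as $\alpha^{(1)},\ldots,\alpha^{(\ell)}$, in order of nondecreasing $|\alpha|$. Here $\ell=\prod_{i\in\Lambda}T_i$. For $0\le j\le\ell$ put
$$\mathfrak q_j=\{Q\in\mathcal O_W:\ \partial^{\alpha^{(1)}}Q,\ldots,\partial^{\alpha^{(j)}}Q\in\mathfrak m\}.$$
Every initial segment of the list is a down-set, so each $\mathfrak q_j$ is an ideal. The factorials above are nonzero in $L$, since $\alpha_i<p$. Hence $y^{\alpha^{(j)}}\in\mathfrak q_{j-1}\setminus\mathfrak q_j$, and we obtain a chain
$$\mathcal O_W=\mathfrak q_0\supsetneq\mathfrak q_1\supsetneq\ldots\supsetneq\mathfrak q_\ell\supset I\mathcal O_W.\qedhere$$
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop: zero}]
Put $E=\deg G$ and assume that $E<p$. Renumber the $v_i$ so that $T_1\ge\ldots\ge T_n$. For $0\le l\le n$ let $I_l$ be the ideal generated by the polynomials
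$$(\partial^\alpha G)(x+a),\qquad a\in(lA)^n,\quad0\le\alpha_i\le l(T_i-1),$$
and let $X_l\subset L^n$ be its zero set. All these generators have degree at most $E$.

Since $0\in A$, we have $X_0\supset X_1\supset\ldots\supset X_n$. Also $\dim X_0\le n-1$, and $0\in X_n$ by (\ref{eq: vanishing}). So there is some $l<n$ with
$$\dim X_l=\dim X_{l+1}=n-c,\qquad1\le c\le n.$$
Let $W$ be a component of $X_{l+1}$ of dimension $n-c$. If $Q\in I_l$, $a\in A^n$ and $\alpha_i<T_i$ for all $i$, then $(\partial^\alpha Q)(x+a)\in I_{l+1}$ by the Leibniz rule. Therefore
\begin{equation}\label{eq: translates}\partial^\alpha Q\text{ vanishes on }W+a\qquad(Q\in I_l,\ a\in A^n,\ \alpha_i<T_i).\end{equation}
In particular every $W+a$ with $a\in A^n$ is a component of $X_l$ of codimension $c$. We bound from below the number of these components and their multiplicities.

\step{The number of translates} Let $H=\{a\in k^n:W+a=W\}$, which is a subgroup of $k^n$. Let $a\in H$ and $w\in W$. Each generator of $I_l$ vanishes at $w+ja$ for $j=0,1,\ldots,E$. These values of $j$ are distinct in $L$ because $E<p$, so the generator vanishes on all of $w+La$. The closure of $W+La$ is thus an irreducible subvariety of $X_l$ containing $W$, and so it equals $W$.

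It follows that $H$ is a $k$-subspace and that $W$ is invariant under its $L$-span. Put $s=n-\dim H$, so that $s\ge c$. Choose $s$ coordinate vectors spanning a complement of $H$. The $M^s$ points of $A^n$ supported on these coordinates are distinct modulo $H$. Hence there are at least $M^s$ distinct varieties $W+a$ with $a\in A^n$.

\step{The multiplicities} Let $\mathfrak p$ be the ideal of $W$, and let $w$ be a smooth point of $W$. The differentials at $w$ of the elements of $\mathfrak p$ form a $c$-dimensional space of linear forms, all of which vanish on $H$. By genericity, $H$ and $v_1,\ldots,v_s$ span $L^n$, so no nonzero form in this space vanishes on all of $v_1,\ldots,v_s$. Hence there are a set $\Lambda\subset\{1,\ldots,s\}$ of size $c$ and elements $Q_i\in\mathfrak p$ $(i\in\Lambda)$ such that $\det(\partial_{v_j}Q_i)_{i,j\in\Lambda}$ does not vanish at $w$.

The translates $Q_i(x-a)$ have the same property for $W+a$. By (\ref{eq: translates}) and the inequalities $T_i\le M\le p$, Lemma \ref{lem: length} applies to $I_l$ and each $W+a$. Combining it with Lemma \ref{lem: bezout} gives
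$$E^c\ge M^s\prod_{i\in\Lambda}T_i.$$
Finally we use $M\ge T_i$ for the $s-c$ indices $i\le s$ outside $\Lambda$, and then the ordering of the $T_i$. This gives
$$E^c\ge M^cT_1\cdots T_s\ge M^cT_1\cdots T_c\ge M^c(T_1\cdots T_n)^{c/n}.\qedhere$$
\end{proof}

\section{Proof of Theorems \ref{thm: cubes} and \ref{thm: general}}

We reduce Theorem \ref{thm: general} to Theorem \ref{thm: full} by restricting $f$ to parallel affine subspaces of dimension $r$. To keep the sumsets small, their direction must be given by bounded integers.

\begin{lem}\label{lem: slice}
Put $C_1=nd^n$. Suppose that $p>C_1$ and that $f\in k[x_1,\ldots,x_n]$ has degree $d\ge2$ and rank $r\ge3$. Then there is an $n\times r$ matrix $U$ with entries in $\{0,1,\ldots,C_1\}$ such that $f_d(Uy)\in k[y_1,\ldots,y_r]$ has degree $d$ and rank $r$.
\end{lem}

\begin{proof}
Since $p>d$, Euler's identity shows that $\{\nabla f_d=0\}$ is the cone over the singular locus of the projective hypersurface $f_d=0$. This locus therefore has dimension $n-r-1$, and is empty if $r=n$. A general linear subspace of $\mathbb P^{n-1}$ of dimension $r-1$ avoids it, and by Bertini's theorem meets the rest of the hypersurface transversally. So for a general matrix $U$ over $\overline k$, the $r$ partial derivatives of $f_d(Uy)$ have no common zero other than the origin.

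Their resultant is thus a nonzero polynomial in the entries of $U$. Its degree is at most $rd(d-1)^{r-1}\le C_1$. The elements $0,1,\ldots,C_1$ are distinct in $k$, so the resultant does not vanish on all of $\{0,1,\ldots,C_1\}^{nr}$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm: general}]
If $r\le2$ the assertion follows from (\ref{eq: trivial}). If $p\le C_1$ it follows from $N(f,A^n)\le M^n\ll M^n/p$. So let $r\ge3$ and $p>C_1$. As before we may assume $0\in A$. Take $U$ from Lemma \ref{lem: slice}. For each $z\in k^n$ the polynomial $f^{(z)}(y)=f(z+Uy)$ has leading form $f_d(Uy)$, so Theorem \ref{thm: full} gives
$$N(f^{(z)},A^r)\ll K^{r(r+1)}\left(M^{r-2+\frac3{r+1}}+\frac{M^r}p\right)(\log M)^r.$$

Put $Z=A-(rC_1)A$. By (\ref{eq: PR}) we have $|Z|\le K^{rC_1+1}M$. If $x\in A^n$ is a zero of $f$ and $y\in A^r$ is arbitrary, then $z=x-Uy$ lies in $Z^n$ and $f^{(z)}(y)=0$. The map $(x,y)\mapsto(z,y)$ is injective, so
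$$N(f,A^n)\,M^r\le\sum_{z\in Z^n}N(f^{(z)},A^r)\ll K^{n(rC_1+1)+r(r+1)}M^n\left(M^{r-2+\frac3{r+1}}+\frac{M^r}p\right)(\log M)^r.$$
Dividing by $M^r$ gives the theorem.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm: cubes}]
A translation of the variables preserves the degree and the rank. So we may assume that $B=A^n$ with $A=\{0,1,\ldots,M-1\}\subset\F_p$. Then $|A+A|\le2M$, and Theorem \ref{thm: general} applies with $K=2$.
\end{proof}

\end{document}
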